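\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\Sb{\overline S}
\newcommand\To{\longrightarrow}
\newcommand\ext{\mathcal Ext}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\Div{Div}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\DeclareMathOperator\rk{rank}
\DeclareMathOperator\coker{coker}
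\DeclareMathOperator\Res{Res}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{thm*}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newenvironment{rmk}{\noindent\textbf{Remark}.}{\medskip}

\title[Bloch's conjecture for symplectic automorphisms]{Hecke modifications, stable pairs and Bloch's conjecture for symplectic automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}\noindent
Given a finite order automorphism of a smooth complex projective surface which fixes every holomorphic 2-form, we show it acts trivially on the Albanese kernel. Together with earlier work in Kodaira dimension $\le1$, this proves Bloch's conjecture for all symplectic automorphisms of surfaces.

We use Hecke modifications to prove a vanishing theorem on derived moduli spaces of equivariant stable pairs. Taking the trace of a dual symmetry turns this into a relation in the Chow group of the square of the surface. A lattice point count shows the relation is nontrivial.
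\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $S$ be a smooth complex projective surface. Its \emph{Albanese kernel}
$$
T(S)\ :=\ \ker\big(\CH_0(S)_{\deg0}\To\operatorname{Alb}(S)\big)
$$
is expected to be controlled by its holomorphic 2-forms \cite{Bl}. The simplest test is an automorphism $\sigma$ which is \emph{symplectic}, meaning it acts as the identity on $H^0(K_S)$. Bloch's conjecture predicts that $\sigma$ acts as the identity on $T(S)$.

For K3 surfaces this was proved by Voisin for involutions \cite{Vo} and by Huybrechts for any finite order \cite{Hu}. Infinite order was treated by Li-Yu-Zhang \cite{LYZ} and Chen-Li \cite{CL}, and abelian surfaces are covered by \cite{CLZ}. Du-Liu \cite{DL1} proved it in Kodaira dimension 1 unless $p_g=q\in\{1,2\}$. In general type with $p_g>0$ it was known only for special surfaces, such as certain genus 2 fibrations \cite{DL2}. When $p_g=0$ it follows from the vanishing of $T(S)$, due to \cite{BKL} and, in general type, to the recent preprint \cite{OAI}. Our main result has no hypotheses on $S$.

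\begin{thm*}\label{main}
A symplectic automorphism of finite order of a smooth complex projective surface $S$ acts as the identity on $T(S)$.
\end{thm*}

In particular, if a finite group acts on $S$ and the resolution $S'$ of the quotient has $p_g(S')=p_g(S)$, then $T(S)_\Q\cong T(S')_\Q$. Surfaces of general type have finite automorphism groups, and Theorem \ref{main} also deals with the exceptions of \cite{DL1}. Combining it with the results above gives the whole conjecture.

\begin{thm*}\label{all}
Every symplectic automorphism of a smooth complex projective surface $S$ acts as the identity on $T(S)$.
\end{thm*}

The proof of Theorem \ref{main} uses none of the cases listed above. It reduces to $G=\langle\sigma\rangle$ of prime order $p$, and then has three parts.

\smallskip\noindent\textbf{A vanishing theorem.}
A nontrivial line bundle of degree 0 on a Jacobian has no cohomology. Arinkin \cite{Ar} extended this to compactified Jacobians of integral planar curves. In Section \ref{hecke} we prove a version for semistable $G$-equivariant sheaves on \emph{every} curve of a numerical class, however reducible or nonreduced. It follows that certain tautological complexes on a projective derived scheme $X$ of equivariant stable pairs have no cohomology.

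\smallskip\noindent\textbf{Taking the trace.}
Tensoring by a character of $G$ defines an automorphism $\tau$ of $X$. As for bundles on curves \cite{NR}, its fixed points are induced from rank one objects on $S$. They are indexed by a negative definite lattice of line bundles $\xi$. Since the cohomology vanishes, so does the trace of $\tau$ on it, and the Lefschetz formula gives a relation in $\CH^2(S\times S)$. Roughly, it reads
\begin{equation}\label{rough}
c\cdot e\ +\ \sum\nolimits_\xi a_\xi\,\xi\times\xi\ =\ 0,
\end{equation}
where $e$ projects to a nontrivial eigenspace of $\sigma$. If $c\ne0$ we are done.

The idea of producing a correspondence by localising with two marked points, and evaluating it with the recursion of \cite{EGL}, is from \cite{OAI}. There a torus acts on a Quot scheme. When $p_g>0$ most of those torus-fixed loci have a trivial piece $H^2(\cO_S)$ in their obstruction sheaves, and contribute zero. On our fixed loci the corresponding piece is $H^2(\cO_S)/H^2(\cO_S)^G$, which vanishes precisely when $\sigma$ is symplectic.

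\smallskip\noindent\textbf{The coefficient.}
We never calculate $c$. Instead we show that if it always vanished then the theta series of the lattice, weighted by any multihomogeneous polynomial of degree $2m$ in each eigenspace, could vanish to order at most $O(m)$. Counting lattice points produces weights for which the order is larger.

\medskip\noindent\textbf{Notation.}
We write $\pi$ for any projection down $S$, and $g(\beta),\,\chi(\beta)$ for the arithmetic genus and Euler characteristic of a divisor class $\beta$. A subscript $G$ on $R\Hom$ or $\chi$ means we take invariants. Duals, fibres and pushforwards are derived. The \emph{degree} of a rational function is its order of growth at infinity.

\section{Set-up}\label{setup}
Until the end of Section \ref{diag} we let $\sigma$ be symplectic of prime order $p$. Set $\zeta=e^{2\pi i/p}$ and $\Sb=S/G$, and let $R\subset S$ be the union of the fixed curves. For $1\le k\le p-1$ put
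$$
H^i_k\ :=\ \{\gamma\in H^i(S,\C)\colon\sigma^*\gamma=\zeta^k\gamma\}.
$$
Choose a general very ample pencil on $\Sb$ with at least three base points, and blow up the free orbits over them. This changes neither $T(S)$ nor $H^0(K_S)$. So we may assume that
\begin{itemize}
\item there is a nef class $B$ with $B^2=0$, positive on each component of $R$, and
\item the spaces $H^2_k$, which all have the same dimension $d$, have $d\ge3$.
\end{itemize}
Since $\sigma$ is symplectic, $\bigoplus_kH^2_k$ is spanned by divisors, and is negative definite on real classes. The divisors $B,\,H_0,\,H,\,A,\,L$ of this Section are all pulled back from $\Sb$.

A \emph{pure sheaf} will mean a $G$-equivariant sheaf $F$ of pure dimension 1 on $S$. It has an invariant support divisor $\dv F$. We fix an ample $H_0$ and define (semi)stability by the slope $\chi(S,F)/(H_0\cdot\dv F)$.

\begin{lem}\label{bound}
There is a constant $c$ such that $-\chi_G(F,F)\le c\,(H_0\cdot\dv F)^2$ for all semistable $F$.
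\end{lem}

\begin{proof}
With $D=\dv F$, the left hand side is at most
$$
\dim\Ext^1_S(F,F)\ =\ D^2+\dim\Hom_S(F,F)+\dim\Hom_S(F,F\otimes K_S).
$$
The Hodge index theorem bounds $D^2$. For a fixed large $a$, both $F$ and $F\otimes K_S$ embed in $F(aH_0)$. Since $\Hom_S(F,F(-H_0))=0$, restriction to a general curve in $|(a+1)H_0|$ is injective on $\Hom_S(F,F(aH_0))$. The restrictions have length $(a+1)H_0\cdot D$.
\end{proof}

So there is a $c'$ with $-\chi_G(F,F)\le c'(B\cdot\dv F)^2$ when $F$ is semistable and supported on $R$. Fix
\begin{equation}\label{H}
H\ :=\ H_0+aB,\qquad a\ge pc'(B\cdot H_0).
\end{equation}

\subsection*{Constellations}
Consider the classical stack of 0-dimensional equivariant sheaves $T$ with $H^0(T)\cong\C[G]$. Let $\cT$ be a resolution of the closure of the locus of free orbits, unchanged over that locus. It is a smooth stack of dimension 1 with a support map $x\colon\cT\to\Sb$. Over the free locus its canonical line bundle $\omega_\cT$ is $x^*K_{\Sb}$. So for a sufficiently ample $A$ on $\Sb$, which we now fix, there are maps
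\begin{equation}\label{A}
\omega_\cT^{-1}\To x^*A
\end{equation}
which are isomorphisms near any given free orbit.

\subsection*{Parameters}
Perturbing a nonzero class in $H^\perp$ gives a divisor $L_1$ which has $L_1\cdot H>0$ but is \emph{not} pseudoeffective. Set
$$
L:=\ell L_1,\qquad M:=K_S+A+pL.
$$
There are constants $\ell_0$ and $c_1\ge2$ such that for $\ell\ge\ell_0$ and $b\ge c_1\ell$,
\begin{equation}\label{adm}
H^0(M)=0,\qquad pbH-M\ \text{ and }\ bH_0-L\ \text{ are ample},\qquad bH^2>K_S\cdot H.
\end{equation}
We call such $(\ell,b)$ \emph{admissible}. Kodaira vanishing then gives
\begin{equation}\label{nosec}
H^0(C,M|_C)\ =\ 0\qquad\text{for every effective }C\equiv pbH.
\end{equation}

Let $v_\nu$ be the numerical equivariant K-theory class of $\bigoplus_{a=0}^{p-1}\sigma^{a*}F_0$, where $F_0$ has rank 0, $c_1(F_0)\equiv bH$ and $\chi(F_0)=\nu+1-g(bH)$. Thus $v_\nu=v_0+\nu\delta$, where $\delta$ is the class of a free orbit. As $v_\nu$ is induced, its fibre at any fixed point is zero in the representation ring of $G$, and
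\begin{equation}\label{pair}
\chi_G(F,v_\nu)\ =\ \chi_G(v_\nu,F)\ =\ -bH\cdot\dv F.
\end{equation}

\section{Removing strata}
Let $\cM^{ss}(v)\subset\cM(v)$ be the derived stacks of semistable and of all pure sheaves of class $v$ \cite{TV,STV}. They are quasi-smooth, with tangent complex $R\Hom_G(F,F)[1]$. They map to the quasi-smooth derived scheme $\Div$ of equivariant line bundles with a nonzero invariant section. This map is defined by the canonical section of the determinant of a 2-term complex of rank 0 \cite{KM}.\footnote{Such complexes, and the exact sequences between them that we use, are locally pulled back from smooth classical stacks of matrices. So identities between their determinants can be checked on a dense open subset of a smooth stack, and then hold in derived families. For instance $\dv$ is additive, and is unchanged by modifications in codimension 2.}

Call a complex on a stack over $\Div$ \emph{acyclic} if its pushforward to $\Div$ is zero. For our stacks of finite type, pushforward commutes with colimits and basechange \cite{DG}. A complex on a quasi-smooth scheme vanishes if all its geometric fibres do. So acyclicity of a family of complexes can be checked at geometric points of the parameter space, and for this reason we allow any algebraically closed ground field containing $\C$ until the end of Section \ref{pairs}.

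By a \emph{stratum} in a quasi-smooth stack $\mathfrak X$ of finite type over $\Div$ we mean a quasi-smooth closed substack $\mathfrak S$ which is the total space of a perfect complex $N'$ over a stack $\mathfrak Z\to\Div$, and whose normal complex $N$ is pulled back from $\mathfrak Z$. The following is the mechanism behind non-abelian localisation \cite{TW,HL}.

\begin{lem}\label{strat}
Let $\cG$ be a perfect complex on $\mathfrak X$ whose restriction to $\mathfrak S$ is an iterated extension of pullbacks of complexes $\cG_j$ on $\mathfrak Z$. If
\begin{equation}\label{pieces}
\cG_j\otimes\det N\otimes\Sym^sN\otimes\Sym^{s'}\!N'^\vee
\end{equation}
is acyclic for all $j,s,s'$, then $\cG$ and $\cG|_{\mathfrak X\setminus\mathfrak S}$ have the same pushforward to $\Div$.
\end{lem}

\begin{proof}
By \cite[Lemma 5.2]{HL} the local cohomology of $\cG$ along $\iota\colon\mathfrak S\hookrightarrow\mathfrak X$ has an exhaustive increasing filtration with graded pieces $\iota_*(\Sym^sN\otimes\iota^!\cG)$. As both stacks are quasi-smooth, $\iota^!\cG$ is a shift of $\iota^*\cG\otimes\det N$. Finally $\cO_{\mathfrak S}$ pushes down to $\Sym N'^\vee$ on $\mathfrak Z$.
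\end{proof}

\section{Hecke modifications}\label{hecke}
On $\cM(v)$ we have the line bundle
$$
\mu(F)\ :=\ \det R\Gamma(S,F\otimes L)\otimes\det R\Gamma(S,F)^{-1}.
$$

\begin{thm}\label{van}
Let $(\ell,b)$ be admissible and $v\ne0$. Let $F'$ be a pure sheaf, possibly zero, such that $v+[F']=v_\nu$ for some $\nu\in\Z$. Then for any points $x_1,\dots,x_j\in S$,
$$
\cG\ :=\ \mu(F)\otimes\det R\Hom_G(F,F')^{-1}\otimes\bigotimes\nolimits_iF_{x_i}^\vee
$$
is acyclic on $\cM^{ss}(v)$.
\end{thm}

We first set up the correspondence used in the proof. Let $U\subset\Div$ be an affine open, with universal divisor $\cD$, and put $\cC:=\cD+\dv F'$. Since $v_\nu$ has zero fibre at the fixed points, $\cC$ descends to a Cartier divisor $\overline\cC\subset U\times\Sb$. Write $\cM_+$ and $\cM_-$ for the parts of $\cM(v)$ and $\cM(v-\delta)$ over $U$. Let $\cH$ be the derived stack of exact sequences
$$
0\To F_-\To F_+\To T\To0,\qquad F_\pm\in\cM_\pm,\quad T\in\cT.
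$$
It has projections $\pi_\pm\colon\cH\to\cM_\pm$ over $U$, and $x\colon\cH\to\Sb$.

\begin{lem}\label{Hk}\
\begin{enumerate}
\item $\pi_-$ is proper and quasi-smooth, with relative dualising complex $\det R\Hom_G(T,F_-)\otimes\omega_\cT[1]$.
\item $\det R\Hom_G(T,F_-\oplus F')\cong x^*\cO(\overline\cC)$, and $x$ factors through $\overline\cC$.
\item Let $\cH^\circ,\,\cD^\circ$ be the parts of $\cH,\,\cD/G$ over an open set in the free locus of $\Sb$. Then both maps $(\pi_\pm,x)\colon\cH^\circ\to\cM_\pm\times_U\cD^\circ$ push $\cO$ forward to $\cO$. Their relative dualising complexes are trivial, and their trace maps are isomorphisms.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given $F_-$, the choice of $F_+$ is the choice of a quotient $\ext^1(F_-,\cO)\to\ext^2(T,\cO)$. Quot schemes are proper, as is the map from $\cT$ to the stack of all $T$. So $\pi_-$ is proper. Also $\cH$ is open in the total space of $R\Hom_G(T,F_-)[1]$ over $\cM_-\times\cT$. This complex has amplitude $[0,1]$ and rank 0, which gives the rest.

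(2) Near the orbit $x$ write $F_-\oplus F'$ as the cokernel of a map $\phi$ of equivariant bundles. Since $v_{\nu-1}$ has zero fibre at the fixed points, we may trivialise both bundles as $W\otimes\cO$ for the \emph{same} representation $W$. Then $R\Hom_G(T,F_-\oplus F')[2]$ is the 2-term complex given by the action of $\phi$ on $(\ext^2(T,\cO)\otimes W)^G$.

The determinant of this action is $\det\phi(x)$. This is clear when $T$ is a free orbit, so it holds on all of $\cT$, for the universal $\phi$, by continuity. The same applies to changes of trivialisation. We get the claimed isomorphism, and it matches the canonical sections. On $\cH$ the extension class is a nowhere zero element of the kernel of our 2-term complex, so these sections vanish.

(3) Here $T$ is a point of $\Sb$ twisted by a line. So $\cH^\circ$ is the derived projectivisation of the 2-term rank 0 complex $F_+^\vee|_x$, and also that of $R\Hom_G(\cO_{Gx},F_-)[1]$. Locally each is pulled back from the standard small resolution of the hypersurface of singular square matrices. That hypersurface is Gorenstein with rational singularities.
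\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
We induct on $H_0\cdot\dv F$.

\smallskip\noindent\textbf{Unstable sheaves.}
Exhaust $\cM(v)$ by the open substacks of finite type on which the maximal slope is bounded. Each is obtained from $\cM^{ss}(v)$ by adding finitely many strata, indexed by the class of the maximal destabilising subsheaf $F_1\subset F$. Writing $F_2=F/F_1$, these have
$$
N=R\Hom_G(F_1,F_2)[1],\qquad N'=R\Hom_G(F_2,F_1)[1].
$$
Tensoring $\cG$ by $\det N$ has the effect, on the $F_1$ factor, of replacing $F'$ by $F'\oplus F_2$. By Serre duality both $N$ and $N'^\vee$ have the form $R\Gamma(S,F_1^\vee\otimes\,\cdot\,)^G$. So their symmetric powers are summands of pushforwards, from powers of $S$, of complexes which involve $F_1$ only through further factors $F_{1,x}^\vee$. Hence \eqref{pieces} is acyclic by induction.

By Lemma \ref{strat} all of these open substacks give the same pushforward of $\cG$. So we may calculate it on the whole of $\cM(v)$, and it still commutes with basechange. The same holds for $v-\delta$.

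\smallskip\noindent\textbf{Sheaves on the fixed curves.}
Suppose $\cM^{ss}(v)$ contains a sheaf $F$ whose divisor $D$ is supported on $R$. By \eqref{pair} the scalar automorphisms of $F$ act on $\cG$ with weight
$$
L\cdot D-bH\cdot D-\chi_G(F,F)-j.
$$
Since $B$ is nef, $B\cdot D\le pb\,(B\cdot H_0)$, so $-\chi_G(F,F)\le ab\,(B\cdot D)$ by \eqref{H}. Thus the weight is at most $(L-bH_0)\cdot D<0$. It is constant on $\cM^{ss}(v)$, so $\cG$ is acyclic.

\smallskip\noindent\textbf{The remaining case.}
We may therefore work near a divisor $D$ which meets the free locus. Choose an affine open in the free locus of $\Sb$ which meets the image of $D$, misses the images of the $x_i$, and over which a map \eqref{A} is an isomorphism. A superscript $\circ$ denotes restriction to this open set. Choose $U\ni D$ so small that $\cD^\circ\to U$ is faithfully flat. Let $W_\pm:=R\Gamma(\cM_\pm,\cG)$, and take tensor products over $\cO(U)$. We must show $W_+=0$.

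The maps $F_{+,x_i}^\vee\to F_{-,x_i}^\vee$ give the first arrow below. The second comes from Lemma \ref{Hk}(1,2) and \eqref{A}:
\begin{align*}
\pi_+^*\cG\ &\To\ \pi_-^*\cG\otimes x^*L^p\otimes\det R\Hom_G(T,F')^{-1}\\
&\To\ \pi_-^*\cG\otimes\omega_{\pi_-}[-1]\otimes x^*\big(L^p\otimes A(-\overline\cC)\big).
\end{align*}
Both are isomorphisms on $\cH^\circ$. The relative dualising sheaf of $\overline\cC/U$ is the sheaf of invariants of $K_S(\cC)|_\cC$. So the trace for the proper map $\cH\to\cM_-\times_U\overline\cC$ gives the middle arrow in
\begin{equation}\label{comp}
W_+\To R\Gamma(\cH,\pi_+^*\cG)\To W_-\otimes R\Gamma(\cC,M)^G\To W_-\otimes\Gamma(\cC^\circ,M)^G.
\end{equation}

By \eqref{nosec}, $R\Gamma(\cC,M)^G$ is a projective $\cO(U)$-module placed in degree 1. Any map from it to the connective module $\Gamma(\cC^\circ,M)^G$ is null. So the composition \eqref{comp} is zero.

On the other hand \eqref{comp} factors through $R\Gamma(\cH^\circ,\pi_+^*\cG)$. By Lemma \ref{Hk}(3) this is $W_+\otimes\cO(\cD^\circ)$, into which $W_+$ injects on cohomology by faithful flatness. It is also $W_-\otimes\Gamma(\cD^\circ,M(-\dv F'))$, and under this identification the trace is induced by
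$$
M(-\dv F')|_{\cD^\circ}\ \hookrightarrow\ M|_{\cC^\circ}.
$$
This injection has flat cokernel over $U$. So \eqref{comp} is injective on cohomology, and $W_+=0$.
\end{proof}

\section{Stable pairs}\label{pairs}
Let $V:=\cO_S\otimes\C[G]$. The derived stack of pairs $s\colon V\to F$, with $F\in\cM(v_\nu)$, is quasi-smooth. Let $\cP_\nu$ be the open substack of \emph{stable pairs}, for which $\coker s$ is 0-dimensional.

\begin{thm}\label{PT}
Fix an admissible $(\ell,b)$ and an integer $j\ge0$. For $\nu\gg0$ and all $x_1,\dots,x_j\in S$, the complex $\cG=\mu(F)\otimes\bigotimes_iF_{x_i}^\vee$ is acyclic on $\cP_\nu$.
\end{thm}

\begin{proof}
Fix $t\gg0$, and take $\nu$ so large that $v_\nu$ has slope $>t$. Let $\cU\supset\cP_\nu$ be the open substack where every pure quotient of $\coker s$ has slope $>t$. A semistable quotient of $F$ either has slope $>t$ or has a nonzero section, so its slope is bounded below. Therefore $\cU$ has finite type. We stratify it in two ways.

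First stratify $\cU\setminus\cP_\nu$ by the class of the last Harder-Narasimhan quotient $F_2$ of $\coker s$. Letting $F_1=\ker(F\to F_2)$, we have $N'=R\Hom_G(F_2,F_1)[1]$ and
$$
N\ =\ \operatorname{Cone}\big(R\Hom_G(F_1,F_2)\To R\Hom_G(V,F_2)\big).
$$
Scaling $F_2$ acts on $N$ and $N'^\vee$ with weight 1. So by \eqref{pair} it acts on \eqref{pieces} with weight at least
$$
L\cdot D_2-j+\rk N\ =\ \chi(S,F_2)+(L+bH)\cdot D_2+\chi_G(F_2,F_2)-j,
$$
where $D_2=\dv F_2$. The first term exceeds $t$. The others are bounded below independently of $t$ and $\nu$, by Lemma \ref{bound} and the bound on the degree of $D_2$. So the weight is positive, and by Lemma \ref{strat} it is enough to prove $\cG$ is acyclic on $\cU$.

Now stratify \emph{all} of $\cU$ by the class of the first Harder-Narasimhan subsheaf $F_1\subset F$, allowing $F_1=F$. Its slope is $>t$, so $(F,s)$ lies in $\cU$ if and only if the induced pair $V\to F_2:=F/F_1$ satisfies the same condition on quotients. Thus $\mathfrak Z$ is a product of $\cM^{ss}([F_1])$ with a stack of pairs $V\to F_2$, and
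$$
N=R\Hom_G(F_1,F_2)[1],\qquad N'=R\Hom_G\big(\!\operatorname{Cone}(V\to F_2),F_1\big)[1].
$$
Again $N$ and $N'^\vee$ have the form $R\Gamma(S,F_1^\vee\otimes\,\cdot\,)^G$. So Theorem \ref{van}, with $F'=F_2$, shows that \eqref{pieces} is acyclic on every stratum.
\end{proof}

\section{The fixed locus}
We now work over $\C$. Dualising a stable pair gives
\begin{equation}\label{E}
0\To V\To E\To F^\vee[1]\To0
\end{equation}
with $E$ torsion free of rank $p$, and every such $V\subset E$ arises in this way. Let $X_\nu$ be the derived fibre of $\cP_\nu$ over $\cO(pbH)$ in the equivariant Picard stack; that is, we fix $\det F$ up to scale. On $X_\nu\times S$ we then have $\det F=\lambda\boxtimes\cO(pbH)$ for a line bundle $\lambda$ pulled back from the linear system.

\begin{lem}
$X_\nu$ is projective and quasi-smooth, with virtual tangent bundle
\begin{equation}\label{Tvir}
R\Hom_G(V,E)-R\Hom_G(E,E)+R\Gamma(\cO_S)^G-\cO.
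\end{equation}
\end{lem}

\begin{proof}
With $C=\dv F$ we have $V\subset E\subset V(C)$, so $X_\nu$ is closed in a relative Quot scheme. It is quasi-smooth if the obstruction space $\Ext^2_G(E/V,E)$ of $\cP_\nu$ surjects onto $H^2(\cO_S)^G$ under the trace. Dually, we need that no invariant 2-form $\omega\ne0$ annihilates $E/V$. If one did then $C\le p\dv(\omega)$, contradicting \eqref{adm}.
\end{proof}

Let $\tau$ multiply the $a$th summand of $V=\cO_S^{\oplus p}$ by $\zeta^a$. It commutes with $G$ up to a character. Twisting the linearisation of $E$ by that character, $\tau$ acts on $X_\nu$. It preserves the map to $\Div$, and it acts on the universal sequence \eqref{E} on $X_\nu\times S$. Its fixed points are the direct sums
$$
E\ =\ \bigoplus\nolimits_a\sigma^{a*}E_0,\qquad\cO_S\hookrightarrow E_0=\cL\otimes I_Z,
$$
with $\tau$ acting on the $a$th summand by $\zeta^a$. The determinant condition says that $\cL(-bH)$ lies in the kernel of the norm map $\Pic(S)\to\Pic^G(S)$.

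Index the components of this kernel by $\xi$. They are translates of an abelian variety of dimension $r$, with Lie algebra $H^1(\cO_S)/H^1(\cO_S)^G$. Their classes, also denoted $\xi$, form a full lattice in the real part of $\bigoplus_kH^2_k$. Set
$$
|\xi|:=-\xi^2/2\in\Z_{\ge0},\qquad\beta:=\xi+bH,
$$
so that $\chi(\beta)=\chi(bH)-|\xi|$ and $g(\beta)=g(bH)-|\xi|$.

Let $P_\xi$ be the translate of the $\xi$th component by $bH$, and let $\cL$ now be a Poincar\'e bundle on $P_\xi\times S$, normalised at a point of $S$. Then $c_1(\cL)=\beta+\eta$ with $\eta\in H^1(P_\xi)\otimes H^1(S)$. On $P_\xi\times S^{[n]}$ we have the family $\cE:=\cL\otimes\mathcal I$. By \eqref{adm}, $R\pi_*\cE$ is a 2-term complex $U_0\to U_1$. Its rank is $\chi(\beta)-n$. The fixed locus is the disjoint union of the schemes
$$
X_{\xi,n}\subset\PP(U_0),\qquad n=\nu-|\xi|,
$$
cut out by the tautological section of $U_1(1)$. Their universal sheaf is $E_0=\cE(1)$. Write $h=c_1(\cO(1))$.

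The $\tau$-fixed part of \eqref{Tvir} is
\begin{equation}\label{fix}
R\pi_*\cE(1)-\cO+T_{S^{[n]}}+H^1(\cO_S)/H^1(\cO_S)^G-H^2(\cO_S)/H^2(\cO_S)^G.
\end{equation}
\emph{The last term is zero because $\sigma$ is symplectic.} What remains is the virtual tangent bundle of the zero locus just described. A virtual cycle depends only on the scheme and the K-theory class of its obstruction theory \cite{Si}. So $[X_{\xi,n}]^{\mathrm{vir}}$ pushes forward to the Euler class of $U_1(1)$. As in the higher Thom-Porteous formula of \cite[Section 3.1]{GT1} and \cite{GT2}, powers of $h$ then push down to Chern classes of $-R\pi_*\cE$.

\subsection*{The Lefschetz formula}
For a K-theory class $W$ with Chern roots $w$ write $\Lambda_y(W):=\prod(1-ye^{-w})$. Let $\psi^k$ be the Adams operations. On $P_\xi\times S^{[n]}$, and on its product with $S$, define
\begin{align*}
\Omega\ &:=\ \td(S^{[n]})\cdot e^{\,p\,c_1(R\pi_*(\cE^\vee-\cE^\vee\otimes L))}\cdot\prod_{a=1}^{p-1}\Lambda_{\zeta^{-a}}\big(R\pi_*(\cE^\vee\otimes\sigma^{a*}\cE)\big),\\
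\ch^{(k)}\ &:=\ \sum_{a=0}^{p-1}\zeta^{ak}\sigma^{a*}\ch(\psi^k\cE),\qquad1\le k\le p-1.
\end{align*}
For $\gamma\in H^*_k$ set $\langle\gamma\rangle:=\pi_*(\ch^{(k)}\gamma)$. To cut down $P_\xi$ we will use
$$
\theta\ :=\ \sum\nolimits_k\pi_*\big(\!\ch^{(k)}\ch^{(p-k)}H\big).
$$
An \emph{insertion} $\alpha$ is a product of classes $\langle\gamma_i\rangle$, with $\gamma_i\in H^2_{k_i}$, whose \emph{weight} $w:=pr+\sum k_i$ is divisible by $p$. Putting $y=e^{-ph}$, let
\begin{equation}\label{J}
J_{\xi,n}(\alpha)\ :=\ \Res_{h=0}\int_{P_\xi\times S^{[n]}}\frac{\alpha\,\theta^r\,\Omega}{\Lambda_y(\psi^pR\pi_*\cE)}\,dh.
\end{equation}

\begin{prop}\label{trace}
For admissible $(\ell,b)$, any insertion $\alpha$, and $\nu\gg0$,
$$
\sum\nolimits_\xi J_{\xi,\nu-|\xi|}(\alpha)\ =\ 0.
$$
The same holds in $\CH^*(S\times S)_\C$ with $\alpha$ replaced by $\ch^{(k)}\boxtimes\ch^{(p-k)}$, once each integrand is multiplied by the Chern character of a numerically trivial line bundle on $P_\xi$.
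\end{prop}

\begin{proof}
By Theorem \ref{PT} and \eqref{E}, the pushforward of $\mu\otimes\lambda^s\otimes E^{\boxtimes w}$ from $X_\nu\times S^w$ to $S^w$ vanishes, for any $s\in\Z$. We may restrict this to diagonals and take summands. Since $\psi^kE$ is a linear combination of Schur functors of degree $k$, it follows that
$$
\cG\ :=\ \mu\otimes\lambda^s\otimes\psi^{k_1}E\boxtimes\psi^{k_2}E\boxtimes\cdots,\qquad\sum k_i=w,
$$
pushes forward to zero in $\tau$-equivariant K-theory.

The virtual Lefschetz-Riemann-Roch formula\footnote{The derived structure sheaf has the class of the virtual structure sheaf \cite{CFK}. The formula then follows by applying \cite{BFQ} to the equivariant normal cone, just as in the numerical version \cite{To} and the nonequivariant Chow version \cite{FG}.} therefore says that
$$
\frac{\ch_\tau(\cG)\,\td(T^{\mathrm{fix}})}{\ch_\tau\Lambda_{-1}(N^{\mathrm{vir}})^\vee}\ \cap\ [X_\nu^\tau]^{\mathrm{vir}}
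$$
pushes forward to zero in the Chow group of the corresponding power of $S$. Here $\ch_\tau$ weights the Chern character of each eigensheaf by its eigenvalue, and $\Lambda_{-1}$ in this one formula is the alternating sum of exterior powers.

The first term of \eqref{Tvir} is $\bigoplus_a\zeta^a\,R\pi_*\cE(1)$. Since $\prod_a(1-\zeta^az)=1-z^p$, it combines with the pushforward down $\PP(U_0)$ to give the residue and the denominator of \eqref{J}. The second term and $\mu$ give $\Omega$, while $\psi^kE$ gives $e^{kh}\ch^{(k)}$.

On the fixed locus $\lambda$ is $\cO(p)$, up to a numerically trivial line bundle on $P_\xi$, and $\mu$ contributes a power of $\cO(p)$. Since $p\,|\,w$ we can choose $s$, independent of $\xi$, to cancel all powers of $e^h$. The eigenvalues of $\tau$ on $\mu$ and $\lambda$ are also independent of $\xi$, because $L\cdot\xi=0$. Finally pair $2r$ of the factors of $S$ with $r$ copies of $\Delta_*H$ to produce $\theta^r$, and pair the others with the $\gamma_i$.
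\end{proof}

\section{Generating series}\label{series}
We recall the recursion of \cite[Section 3]{EGL}. Take any polynomial in the Chern classes of $T_{S^{[n]}}$ and of the $m$ pullbacks of $\mathcal I$ to $S^{[n]}\times S^m$. Its pushforward to $S^m$ is a universal polynomial in the diagonals and the Chern classes of the factors. The recursion uses only Grothendieck-Riemann-Roch and pushforward formulae, so it holds in Chow groups; compare \cite{OAI}.

By Grothendieck-Riemann-Roch again, we can write all of our classes on $P_\xi\times S^{[n]}$ as pushforwards from extra copies of $S$. So our integrals are universal linear combinations of \emph{graph integrals}. The vertices of a graph are copies of $S$. An edge imposes the condition $x'=\sigma^ax$ between its two ends. Vertices carry Chern classes of $S,\,L,\,\cL$, and any inserted classes. The integral is the product of those of the connected components.

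Let $\cL^{[n]}:=\pi_*(\cL\otimes\cO/\mathcal I)$ be the tautological bundle, treat $y$ as a variable, and set
$$
\Phi_\xi(\alpha)\ :=\ \sum_{n\ge0}q^n\int_{P_\xi\times S^{[n]}}\alpha\,\theta^r\,\Omega\,\Lambda_y(\psi^p\cL^{[n]})\ \in\ \C[y][\![q]\!].
$$
Let $Z_\xi$ be the same series with $P_\xi$ replaced by one of its points and $\alpha\,\theta^r$ by 1.

\begin{prop}\label{gauss}
There are $f_k,\ u_k=u_{p-k}$ and $\vartheta$ in $\C[y][\![q]\!]$, independent of $\xi,\ell,b$, such that for all $\gamma_k\in H^2_k$,
\begin{equation}\label{G}
\Phi_\xi\big(e^{\sum\langle\gamma_k\rangle}\big)\ =\ \vartheta\,Z_\xi\,\exp\Big(\sum\nolimits_kf_k\,(\xi\cdot\gamma_k)+\tfrac12\sum\nolimits_ku_k\,(\gamma_k\cdot\gamma_{p-k})\Big).
\end{equation}
At $q=0$ the series $f_k$ and $\vartheta$ are nonzero constants. Moreover
\begin{equation}\label{Z}
Z_\xi\ =\ \kappa_\xi\exp(A_0+bA_1+b^2A_2)
\end{equation}
with $\kappa_\xi>0$ and $A_i\in q\,\C[y][\![q]\!]$ independent of $b$. At $y=0$ it is independent of $b$. Inserting a class of positive degree from $P_\xi$ makes $\Phi_\xi$ vanish.
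\end{prop}

\begin{proof}
Omit $\theta^r$ for now, and push forward only to $P_\xi$. Allow the $\gamma_k$ to have components $\varepsilon_k\in H^3_k$, with odd formal coefficients. Divide by
$$
\kappa_\xi\ :=\ \prod\nolimits_{a\ne0}(1-\zeta^{-a})^{\chi(\sigma^{a*}\xi-\xi)},
$$
which is positive because $a$ and $p-a$ have the same exponent. Each coefficient of the resulting series is a universal polynomial in connected graph integrals.

Replacing $S$ by $t$ disjoint copies multiplies each connected integral by $t$, and raises the series to the power $t$. Differentiating at $t=0$ shows its logarithm is a universal \emph{linear} combination of connected integrals.

Contract a spanning tree to write a connected integral as an integral over $S$. Any further edge contributes a class in $H^4(S)$. Invariant classes are orthogonal to the $H^2_k$. So each connected integral is a multiple of one of the following:
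\begin{enumerate}
\item a number involving no $\gamma_k,\varepsilon_k$ or $\eta$, which is a polynomial of degree $\le2$ in $b$;
\item $\xi\cdot\gamma_k$ or $\gamma_k\cdot\gamma_{p-k}$;
\item $\int_S\eta\,\varepsilon_k\in H^1(P_\xi)$;
\item a class of positive degree on $P_\xi$ which involves no $\varepsilon_k$.
\end{enumerate}

In cohomology $\theta$ is a linear combination of products $\langle\varepsilon\rangle\langle\varepsilon'\rangle$ with $\varepsilon\in H^3_k$ and $\varepsilon'\in H^3_{p-k}$. This is because the other K\"unneth components of $\Delta_*H$ involve $H^4(S)$, which is invariant. So inserting $\theta^r$ produces $2r$ factors of type (3). They fill the top degree of $P_\xi$, and their integral defines $\vartheta$. They kill the terms of type (4) and any other class of positive degree on $P_\xi$. Types (1) and (2) now give \eqref{G} and \eqref{Z}. At $y=0$ the integrand of $Z_\xi$ does not involve $b$.

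When $n=0$ we find $f_k=pk$ and
$$
\theta\ =\ p^2\sum\nolimits_kk(p-k)\int_S\eta_k\,\eta_{p-k}\,H,
$$
where the $\eta_k$ are the eigencomponents of $\eta$. By hard Lefschetz this is a nondegenerate 2-form on $P_\xi$. So $\vartheta|_{q=0}=\int\theta^r\ne0$.
\end{proof}

Expand $\Phi_\xi(\alpha)=\sum_{n,i}\Phi_{n,i}\,q^n(1-y)^i$; only terms with $i\le n$ occur. By the last part of Proposition \ref{gauss} we may replace $R\pi_*\cE$ in \eqref{J} by $\cO^{\oplus\chi(\beta)}-\cL^{[n]}$. Since $dh=d(1-y)/py$, this gives
\begin{equation}\label{JPhi}
p\,J_{\xi,n}(\alpha)\ =\ \sum_{i<\chi(\beta)}\Phi_{n,i}\,.
\end{equation}
In particular, \emph{if $n<\chi(\beta)$ then $pJ_{\xi,n}(\alpha)$ is the coefficient of $q^n$ in $\Phi_\xi(\alpha)|_{y=0}$.}

\section{Polynomiality}
Proposition \ref{trace} concerns large $n$, while \eqref{JPhi} is simplest for small $n$. We connect the two using compactified Jacobians, much as in \cite{PT}.

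\begin{lem}\label{deg}
For an insertion $\alpha$ of weight $w$, and any $b$ and $i$, the series $\sum_n\Phi_{n,i}\,q^n$ is a rational function of degree at most
$$
e\ :=\ g(\beta)-1-L\cdot\beta+w/p.
$$
\end{lem}

\begin{proof}
First take $b\gg0$, depending on $\xi,\ell$ and $i$. The class $h$ is pulled back from the bundle of linear systems $\PP(\pi_*\cL)\to P_\xi$. We get $\Phi_{n,i}/p$ by inserting $y(1-y)^{\chi(\beta)-1-i}$ into the Lefschetz integral over $X_{\xi,n}$. On $\PP(\pi_*\cL)$ this class is a sum of cycles of dimension $\le i+r$.

The non-integral curves have codimension $>i+r$, by \cite[Proposition 5.1]{KT}. So we can move these cycles into the locus of integral curves. Over that locus $X_{\xi,n}$ is the relative Hilbert scheme of $n$ points on the curves. It and the relative compactified Jacobian $\overline J_n$ are flat, with integral fibres of the expected dimension \cite{AIK}. Thus $X_{\xi,n}$ is the projectivisation of the 2-term complex $R\pi_*\cF$ over $\overline J_n$, with its natural cycle. Here $\cF$ is the (twisted) universal sheaf, with $\chi(\cF)=n+1-g(\beta)$.

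Now rewrite the integrand in terms of $F=\bigoplus_a\sigma^{a*}\cF(1)$, letting $z$ denote this new hyperplane class. Up to trivial bundles \eqref{Tvir} equals $R\Hom_G(V,F)-R\Hom_G(F,F)$, and its second term is pulled back from $\overline J_n$. The bundle $\mu$ contributes $e^{p(L\cdot\beta)z}$. Since $\ch_\tau\psi^kV=0$, each $\psi^kE$ contributes $e^{-kz}$. Setting $m:=L\cdot\beta-w/p$, the pushforward to $\overline J_n$ is
\begin{equation}\label{jac}
\Xi\cdot\Res_{z=0}\frac{e^{pmz}\,dz}{\Lambda_{e^{-pz}}(\psi^pR\pi_*\cF)}\,,
\end{equation}
where $\Xi$ collects the factors pulled back from $\overline J_n$.

Change variable to $e^{pz}$. If $m+\chi(\cF)>0$, that is if $n>e$, there is no pole at 0. Expanding at $\infty$ then shows the residue is $\frac1p\ch\psi^p\Sym^m(R\pi_*\cF)^\vee$, read as zero if $m<0$. Tensoring by $\cO(tH)$ identifies $\overline J_n$ with $\overline J_{n+tH\cdot\beta}$, and changes both this class and $\Xi$ polynomially in $t$. So $\Phi_{n,i}$ is a quasi-polynomial in $n$ for $n>e$. This proves the Lemma for $b\gg0$.

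The same calculation gives $Z_\xi|_{y=1}$, with the cycle being a single smooth curve $D$ and $w=0$. By Grothendieck-Riemann-Roch $\Xi$ is then a constant, independent of $n$. Also $\psi^p$ multiplies integrals over the Jacobian by $p^{g(\beta)}$. So up to a constant \eqref{jac} integrates to $\chi(D^{[n]},\cO(m))$, and
\begin{equation}\label{y1}
Z_\xi|_{y=1}\ =\ \kappa_\xi\,(1-q)^{g(\beta)-1-L\cdot\beta}.
\end{equation}
By \eqref{Z} this holds for all $b$.

It follows from \eqref{G}, \eqref{Z} and \eqref{y1} that $(1-q)^{-e}\sum_n\Phi_{n,i}\,q^n$ is a polynomial in $b$, of degree $\le2i$, with coefficients in $\C[\![q]\!]$. For $b\gg0$ it lies in the vector space of rational functions of degree $\le0$. By interpolation it does so for all $b$.
\end{proof}

\begin{prop}\label{poly}
After increasing $\ell_0$, there is a constant $c_2$ with the following property. Fix $\ell\ge\ell_0$ and insertions $\alpha_\xi$ of the same weight $w\le\ell^2$. Suppose that for every $b\ge c_1\ell$ we have $\sum_\xi J_{\xi,\nu-|\xi|}(\alpha_\xi)=0$ for $\nu\gg0$. Then
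\begin{equation}\label{theta}
\sum\nolimits_\xi q^{|\xi|}\,\Phi_\xi(\alpha_\xi)\big|_{y=0}
\end{equation}
is a polynomial in $q$ of degree at most $c_2\ell^2$.
\end{prop}

\begin{proof}
Fix $b$. By \eqref{JPhi} only the finitely many $\xi$ with $|\xi|<\chi(bH)$ contribute to
$$
\sum\nolimits_\nu q^\nu\sum\nolimits_\xi J_{\xi,\nu-|\xi|}(\alpha_\xi).
$$
By Lemma \ref{deg} this series is a rational function of degree at most $e_b:=g(bH)-1-bL\cdot H+w/p$. By hypothesis it is a polynomial. So its coefficients vanish for $\nu>e_b$.

For $\nu<\chi(bH)$ they are, up to the factor $p$, the coefficients of \eqref{theta}, which does not depend on $b$. Finally
$$
\chi\big((b-1)H\big)-e_b\ =\ b\,\big(\ell L_1\cdot H-H^2-K_S\cdot H\big)-w/p+\text{const}
$$
is positive for $\ell\gg0$, $b\ge c_1\ell$ and $w\le\ell^2$. So \eqref{theta} has no terms in any of the ranges $\chi((b-1)H)\le\nu<\chi(bH)$, $b\ge c_1\ell$.
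\end{proof}

\section{The coefficient of the diagonal}\label{diag}
From now on we set $y=0$ in $f_k,\,u_k,\,\vartheta$ and $Z_\xi$. The next two results together prove Theorem \ref{main} for prime order.

\begin{prop}\label{rat}
If $\sigma$ acts nontrivially on $T(S)_\Q$ then every $u_k$ is a rational function of $q$.
\end{prop}

\begin{proof}
Fix $k$ and $\ell\ge\ell_0$ with $\ell^2\ge pr+p$. Take the codimension 2 part of the relation in $\CH^*(S\times S)_\C$ of Proposition \ref{trace}, and expand it into graphs as in Section \ref{series}. There are two marked vertices, which are not integrated out. We count each factor $\Delta_*H$ of $\theta^r$ as an edge. Each $\ch^{(k')}$ is an eigenvector for $\sigma$, so we may apply the corresponding projector at its vertex in every term.

If the marked vertices lie in the same component, the term is supported on the union of the graphs of the $\sigma^a$. In codimension 2 it is therefore a multiple of the idempotent $e\in\C[G]$ which projects to $H^*_k$. If they lie in different components, the term is a correspondence which factors through Tate twists of the motive of $P_\xi$. So the relation reads
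\begin{equation}\label{rel}
\Big(\sum\nolimits_\xi c_{\xi,\nu-|\xi|}\Big)\,e\ +\ \Gamma\ =\ 0,
\end{equation}
where $c_{\xi,n}\in\C$ and $\Gamma$ factors through motives of abelian varieties.

Suppose the coefficient of $e$ is nonzero. Let $t_2(S)$ be the transcendental motive \cite{KMP}. Its cohomology is $H^2_{\mathrm{tr}}(S)$, its Chow group is $T(S)$, and $\CH^2(S\times S)$ acts on it through a ring homomorphism. By \eqref{rel} the summand $e\,t_2(S)$ is a summand of a sum of twisted motives of abelian varieties, so it is finite dimensional. It has no cohomology, since $\sigma$ is symplectic. By Kimura's theorem \cite{Ki} it is zero. So one primitive $p$th root of unity is not an eigenvalue of $\sigma$ on $T(S)_\C$. As the action is defined over $\Q$, none is, contrary to our hypothesis.

Therefore $\sum_\xi c_{\xi,\nu-|\xi|}=0$ for all admissible $b$ and $\nu\gg0$. To identify $c_{\xi,n}$, use $d\ge3$ to choose $\gamma\in H^2_k$ with $\xi\cdot\gamma=0$ and $\gamma\cdot\bar\gamma=-1$. Put $\alpha_\xi=\langle\gamma\rangle\langle\bar\gamma\rangle$, and pair the $\xi$th contribution with $\gamma\boxtimes\bar\gamma$. A term in which the marked vertices are separated pairs to zero: in the list in the proof of Proposition \ref{gauss}, the component containing $\gamma$ gives either $\xi\cdot\gamma$ or a class of type (4). Hence
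$$
c_{\xi,n}\ =\ -J_{\xi,n}(\alpha_\xi),\qquad\text{while}\qquad\Phi_\xi(\alpha_\xi)\big|_{y=0}\ =\ -u_k\,\vartheta\,Z_\xi
$$
by \eqref{G}. So Proposition \ref{poly} shows that $u_k\Theta$ is a polynomial, where $\Theta:=\vartheta\sum_\xi q^{|\xi|}Z_\xi$. Applying Propositions \ref{trace} and \ref{poly} to $\alpha=1$ shows that $\Theta$ is a polynomial too. Its constant term $\vartheta(0)\sum_{|\xi|=0}\kappa_\xi$ is nonzero.
\end{proof}

\begin{prop}\label{irr}
The $u_k$ are not all rational functions of $q$.
\end{prop}

\begin{proof}
Suppose they are, with common denominator $\Delta(q)$, $\Delta(0)\ne0$. Sum \eqref{G} over $\xi$ with weights $q^{|\xi|}$, at $y=0$. Consider the parts which are homogeneous of degree $m_k$ in each $\gamma_k$. If $pr+\sum km_k$ is divisible by $p$ and at most $\ell^2$, this part is a polynomial in $q$ of degree $\le c_2\ell^2$, by Propositions \ref{trace} and \ref{poly}.

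Multiply by $\exp\big(-\frac12\sum u_k\,\gamma_k\cdot\gamma_{p-k}\big)$ and take the part of degree $2m$ in every $\gamma_k$. It involves only the parts just considered, provided $\ell^2\ge pr+p(p-1)m$. We may choose such an $\ell$ with $\ell^2=O(m)$. Then
$$
\Delta^{(p-1)m}\,\vartheta\,\prod\nolimits_kf_k^{2m}\cdot\sum\nolimits_\xi q^{|\xi|}Z_\xi\prod\nolimits_k(\xi\cdot\gamma_k)^{2m}
$$
is a polynomial in $q$ of degree at most $c_3m$, for a constant $c_3$ and all $m\ge1$. The prefactor is nonzero at $q=0$. Taking linear combinations, we find that if $Q$ is any polynomial on $\bigoplus_kH^2_k$ which is homogeneous of degree $2m$ on each summand, then
\begin{equation}\label{order}
\sum\nolimits_\xi q^{|\xi|}Z_\xi\,Q(\xi)\quad\text{is zero, or vanishes to order}\ \le c_3m\ \text{at}\ q=0.
\end{equation}

The polynomials which are homogeneous of degree $m$ on each summand form a space of dimension $\binom{m+d-1}{d-1}^{p-1}$, which grows like $m^{(d-1)(p-1)}$. The number of lattice points with $|\xi|\le c_3m$ is $O(m^{d(p-1)/2})$. Since $d\ge3$ we have $d-1>d/2$. So for large $m$ some nonzero $Q_0$ in this space vanishes at all those points.

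Complex conjugation exchanges $H^2_k$ and $H^2_{p-k}$, so $Q:=Q_0\overline{Q_0}$ is homogeneous of degree $2m$ on each summand. It is nonnegative on the lattice, and not identically zero there because the lattice is Zariski dense. As $Z_\xi|_{q=0}=\kappa_\xi>0$, the series \eqref{order} is nonzero and vanishes to order $>c_3m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Roitman's theorem \cite{Ro} $T(S)$ is torsion free, so we may work over $\Q$. Let $\sigma$ have order $n$, and let $p$ be a prime dividing $n$. By Propositions \ref{rat} and \ref{irr}, $\sigma^{n/p}$ acts trivially on $T(S)_\Q$. So $T(S)_\Q\cong T(S')_\Q$ equivariantly, where $S'$ is the minimal resolution of $S/\langle\sigma^{n/p}\rangle$. On $S'$ the automorphism $\sigma$ is symplectic of smaller order, and we conclude by induction.
\end{proof}

\section{Automorphisms of infinite order}
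\begin{proof}[Proof of Theorem \ref{all}]
In general type $\sigma$ has finite order, so Theorem \ref{main} applies. Otherwise $T(S)=0$ when $p_g=0$ \cite{BKL}, so we may take $S$ minimal with $p_g>0$. The result is proved for K3 surfaces in \cite{CL}, and for abelian surfaces in \cite{CLZ}. In Kodaira dimension 1 it is proved in \cite{DL1} unless $p_g=q\in\{1,2\}$.

In these last cases $\chi(\cO_S)=1$. So the elliptic fibration $f\colon S\to C$ has a base of genus $q\ge1$, and its Jacobian fibration $J\to C$ has singular fibres. The induced automorphism $\sigma_J$ of $J$ preserves the zero section and permutes the singular fibres. It therefore has finite order. It is symplectic, because $H^0(K_S)$ and $H^0(K_J)$ are both canonically $H^0(K_C\otimes(R^1f_*\cO_S)^\vee)$. So it acts trivially on $T(J)$ by Theorem \ref{main}.

A general point of $J$ is a degree 0 divisor class on a fibre of $f$. This defines an equivariant map $T(J)_\Q\to T(S)_\Q$. It is onto, as in \cite{BKL}: if $\Sigma$ is a multisection of degree $n$, then composing with the rational map $S\dashrightarrow J$ given by $s\mapsto ns-\Sigma\cap f^{-1}f(s)$ gives multiplication by $n$ on $T(S)_\Q$.
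\end{proof}

\begin{rmk}
Nothing in Sections \ref{setup}--\ref{diag} requires the action to be free, or $S$ to be minimal or regular. The symplectic hypothesis enters the construction of the relation only through \eqref{fix}. Without it the fixed loci would have a trivial obstruction, and \eqref{rough} would read $0=0$.
\end{rmk}

\end{document}
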